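# The Enskog equation from hard-sphere dynamics in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear Enskog equation from Newton's laws for hard spheres of fixed diameter, at a reduced density of order one, as the dimension $d$ tends to infinity. On a fixed fraction of the mean free time, the error is $O(d^{-3/2}\log^3 d)$, uniformly in the volume. Dimension-free bounds on the cumulants show that typical configurations follow the equation. We also prove that a given pair of spheres collides twice with a frequency at least of order $d^{-3/2}$, so that not all collision loops are exponentially rare.

## 1 Introduction

Enskog's equation [7] is the standard kinetic description of a dense gas of hard spheres. It differs from Boltzmann's equation in that the centres of two colliding spheres are one diameter apart. This accounts for the collisional transfer of momentum and energy, and for a non-ideal pressure.

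Its microscopic status is less clear than that of Boltzmann's equation. In the Boltzmann–Grad limit of Lanford [11] and of Deng, Hani and Ma [5], the diameter disappears. There the Enskog equation serves only as an intermediate approximation [14]. At positive diameter it has been obtained from stochastic collision rules [15], or as the first term of an exact series whose other terms are kept [10].

Elskens and Frisch [6] proposed a regime in which the equation should be exact for the deterministic dynamics, namely infinite dimension. They argued from the binary collision expansion that loop diagrams are exponentially small in $d$. This is the dynamical counterpart of the truncation of the virial series found in [8]. To our knowledge their prediction has not been proved. At densities larger by a factor $d$, a different theory with memory is expected [12].

We consider spheres of diameter $1$. The *reduced density* $\rho$ is the mean number of centres in a ball of radius $1$, and it will be of order one. The velocity components are of order one, and time is scaled so that $\dot x=v/d$. Each sphere then has a collision rate of order $\rho$. The Enskog equation reads

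$$
\partial_t f+\frac1d\,v\cdot\nabla_x f=Q(f,f), \tag{1.1}
$$

$$
Q(f,f)(x,v)=\int\big((w-v)\cdot\omega\big)_+\big[f(x,v')f(x+\omega,w')-f(x,v)f(x-\omega,w)\big]\,dw\,d\omega .
$$

Here $d\omega$ is the uniform probability on the unit sphere, and

$$
v'=v+((w-v)\cdot\omega)\,\omega,\qquad w'=w-((w-v)\cdot\omega)\,\omega .
$$

The modified equation of [2] contains in addition the equilibrium pair correlation at contact. For the states of Proposition 1 below, this factor is exponentially close to $1$.

We prove the following properties.

1. *Kinetic limit* (Theorem 1). For a time of order $1/\rho$, the correlation functions are within $O(d^{-3/2}\log^3d)$ of the tensor powers of the solution of (1.1). The initial profile needs no regularity.

2. *Concentration* (Theorem 2). At small fixed reduced density, the cumulants of the empirical measure satisfy bounds that are uniform in $d$. Hence (1.1) describes individual configurations with overwhelming probability.

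3. *Repeated collisions* (Theorem 3). At equilibrium, the sequences of collisions $(12)(13)(12)$ occur at a rate per sphere of at least $\big(\frac{\sqrt2}{16\pi}-o(1)\big)\rho^2d^{-3/2}$. These loops are only polynomially rare.

The precision in item 1 is enough to distinguish (1.1) from Boltzmann's equation. If $M$ is the standard Maxwellian, then

$$
Q(\rho M,\rho M)(x,v)=-\rho(x)M(v)\;v\cdot\int\omega\,\rho(x+\omega)\,d\omega .
$$

For a profile such as $\rho(x)=\rho_0\big(1+\frac12\cos(\sqrt d\,x_1)\big)$, this has size $d^{-1/2}$ in $L^1_v$. Boltzmann's operator vanishes on the same datum.

The main restriction concerns the time, as in Lanford's theorem. We cover a fixed fraction of the mean free time. In high dimension a velocity needs about $d$ collisions to relax, and we prove nothing on that longer scale. In particular we do not obtain the transport coefficients computed in [6]. Nor do we claim that the rate in Theorem 1 is optimal for the one-particle distribution.

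Section 2 explains the method. Section 3 defines the model and proves the kinetic limit. Section 4 treats the cumulants, and Section 5 the repeated collisions.

## 2 Strategy

Both the correlation functions and the solution of (1.1) can be written as sums over collision trees [11]. Since (1.1) retains the diameter, the two sums agree term by term until two spheres of a tree touch a second time. At low density such recollisions are rare because the spheres are small. Here the spheres are not small, and we use concentration of measure instead.

The contact vectors of a typical tree are almost orthogonal, and the centres move by $O(d^{-1/2})$ only. Two spheres at distance $k\ge2$ in the tree therefore remain at distance about $\sqrt k$ in space, and cannot meet.

Two neighbours in the tree can meet again. For this, a third sphere must reverse their normal relative velocity. A collision in an almost orthogonal direction changes that velocity by about $d^{-1/2}$. So the first collision must be grazing to within $d^{-1/2}$, which has probability $d^{-1}$ under the flux measure. The third sphere must also arrive within a time $d^{-1/2}$, before the tangential motion separates the pair. The product of these two probabilities gives the exponent $3/2$.

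For the cumulants we use the control by minimally connected graphs introduced in [3], in the form based on physical trajectories given in [4]. To make it independent of $d$, we give each sphere the weight $1+|v|^2/d$. Collisions conserve the total weight, and the volume of a collision cluster is then bounded by a weighted Cayley formula.

## 3 Collision trees

### 3.1 Hard-sphere model

Let $\mathbb T=(\mathbb R/\ell\mathbb Z)^d$ with $\ell\ge d$. No constant below depends on $\ell$. Let $B(x)$ be the open ball of radius $1$ centred at $x$, and let $b$ be its volume. We set

$$
\mu=\ell^d/b,\qquad M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}.
$$

We write $z=(x,v)$ and $Z_n=(X_n,V_n)=(z_1,\dots,z_n)$. The phase space of $n$ spheres is

$$
\mathcal D_n=\{Z_n:\ |x_i-x_j|>1\text{ for } i\ne j\}.
$$

The spheres move by $\dot x_i=v_i/d$ and collide elastically. This defines a flow almost everywhere [1].

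The initial configuration is random, with a symmetric density for each value of the number of spheres. The correlation functions $F_n$ are normalized by

$$
\mathbb E\sum_{i_1,\dots,i_n\text{ distinct}}h\big(z_{i_1}(t),\dots,z_{i_n}(t)\big)=b^{-n}\int F_n(t)\,h\,dZ_n .
$$

Thus $\int F_1\,dv$ is the reduced density.

We use the following elementary facts for large $d$. For a unit vector $e$, the variable $\omega\cdot e$ has variance $1/d$ and density at most $\sqrt d$. It also satisfies

$$
\mathbb P(|\omega\cdot e|\ge s)\le 2e^{-ds^2/2}. \tag{3.1}
$$

The unit ball of $\mathbb R^{d-1}$ has volume at most $b\sqrt d$. Consequently,

$$
\text{a unit ball moving with }\dot x=w/d\text{ sweeps new volume at a rate at most } b|w|/\sqrt d. \tag{3.2}
$$

### 3.2 Initial states

Let $F_n^0=F_n(0)$ and $f^0=F_1^0$. We assume that for some $\lambda>0$ and $\delta\ge0$, and for all $n\geq1$,

$$
0\le F_n^0\le\lambda^nM^{\otimes n},\qquad
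\big|F_n^0-(f^0)^{\otimes n}\big|\le\delta\,n^2\lambda^nM^{\otimes n}\quad\text{everywhere on }\mathcal D_n. \tag{3.3}
$$

The usual initial states satisfy this with $\delta$ exponentially small. Let $0\le a(x,v)\le\lambda M(v)$ be a Borel function. Denote by $\mathbb P_a$ the law of the Poisson process of intensity $a(z)\,dz/b$, conditioned on the absence of overlaps.

**Proposition 1.** *If $\lambda<1$, then $\mathbb P_a$ satisfies (3.3) with*

$$
\delta=\frac{2\lambda}{1-\lambda}\Big(\frac{15}{16}\Big)^{d/2}.
$$

*Moreover $e^{-\lambda}a\le f^0\le a$. For any $k$ points, the probability that no centre lies within distance $1$ of them is at least $e^{-k\lambda}$.*

*Proof.* Put $\alpha(x)=\int a(x,v)\,dv\le\lambda$. For a Borel set $U$, let $\mathcal Z(U)$ be the hard-sphere partition function with activity $\alpha/b$ and centres in $U$. Set

$$
r(x,U)=\mathcal Z(U\setminus B(x))/\mathcal Z(U)\le1 .
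$$

On $\mathcal D_n$ we have

$$
F_n^0(Z_n)=\prod_{i=1}^n a(z_i)\;r\Big(x_i,\ \mathbb T\setminus\bigcup_{j<i}B(x_j)\Big). \tag{3.4}
$$

The product of the factors $r$ is the probability that the balls $B(x_i)$ contain no centre.

We use the recursion of Michelen and Perkins [13]. Remove $B(x)$ from $U$ gradually, in the order of the first coordinate, and differentiate $\log\mathcal Z$. This gives

$$
r(x,U)=\exp\Big(-\frac1b\int_{B(x)\cap U}\alpha(y)\,r(y,U_y)\,dy\Big). \tag{3.5}
$$

Here $U_y$ is obtained from $U$ by deleting the points of $B(x)$ that precede $y$. In particular $r\ge e^{-\lambda}$, which proves the last two assertions.

Fix a point $x'$ and compare (3.5) for $U$ and for $U\setminus B(x')$. Suppose that $|r(y,U)-r(y,U\setminus B(x'))|\le D(y)$ for all $y$ and $U$. Then the same bound holds with $D$ replaced by

$$
x\mapsto\frac\lambda b\int_{B(x)}\big(\mathbf 1_{B(x')}+D\big)(y)\,dy .
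$$

Starting from $D=1$ and iterating, we obtain

$$
|r(x,U)-r(x,U\setminus B(x'))|\le\sum_{k\ge1}\lambda^k\,\mathbb P\big(x+S_k\in B(x')\big),
$$

where $S_k$ is a sum of $k$ independent uniform points of $B(0)$.

If $|y-x'|\ge1/2$, the set $B(y)\cap B(x')$ lies in a ball of radius $\sqrt{15/16}$. If $k\ge2$, the event $|x+S_{k-1}-x'|<1/2$ has probability at most $2^{-d}$. For $|x-x'|\ge1$, each probability in the sum is therefore at most $2(15/16)^{d/2}$, and the sum is at most $\delta$.

Hence the $i$-th factor $r$ in (3.4) differs from $r(x_i,\mathbb T)$ by at most $(i-1)\delta$. This proves (3.3). ∎

### 3.3 The kinetic limit

Set $T^\star=\min\big(1,\frac1{100\lambda}\big)$. We denote by $f$ the mild solution of (1.1) with datum $f^0$ that is given by the Duhamel series (3.7). Lemma 1 shows that this series converges on $[0,T^\star]$.

**Theorem 1 (Enskog equation).** *Assume (3.3), with any $\lambda>0$, and let $n\ge1$. There are $C=C(n,\lambda)$ and $d_0=d_0(n)$ such that, for $d\ge d_0$ and $t\le T^\star$,*

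$$
\int\big|F_n(t,Z_n)-f(t)^{\otimes n}(Z_n)\big|\,dV_n\le C\Big(\delta+\frac{\log^3d}{d^{3/2}}\Big)
$$

*for almost every $X_n$ whose mutual distances are at least $2$. For $n=1$ there is no restriction on the position.*

The proof occupies the rest of this section.

### 3.4 Hierarchy and pseudo-trajectories

The correlation functions solve the BBGKY hierarchy. The unit sphere has area $db$, and this cancels the factor $1/d$ in the speeds and the factor $1/b$ in the normalization. The hierarchy is therefore

$$
\partial_tF_n+\frac1d\,V_n\cdot\nabla_{X_n}F_n=\sum_{i=1}^n\int (w-v_i)\cdot\omega\;F_{n+1}(Z_n,x_i+\omega,w)\,dw\,d\omega,
$$

with elastic reflection on $\partial\mathcal D_n$. We recall its standard series solution [11, 9]. Its validity almost everywhere, for measurable data with Maxwellian bounds, is proved in [16].

Start at time $t$ from $n$ *roots* in the configuration $Z_n$. Choose times $t>t_1>\dots>t_m>t_{m+1}=0$, unit vectors $\omega_i$ and velocities $v_i$. For each $i$, choose also a *parent* $a_i$ among the roots and the labels $1,\dots,i-1$.

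Run the dynamics backwards. At time $t_i$, add sphere $i$ at the position $x_{a_i}(t_i)+\omega_i$ with velocity $v_i$, and put

$$
u_i=\big(v_i-v_{a_i}(t_i^+)\big)\cdot\omega_i .
$$

If $u_i>0$, add $u_i\omega_i$ to the velocity of $a_i$ and subtract it from that of $i$. In all cases the normal relative velocity of the pair just below $t_i$ is $-|u_i|$.

We write $N=n+m$. For each of the $N$ spheres, $v_p$ denotes the velocity with which it is introduced, and $v_p(s)$ its velocity at time $s$.

Between the times $t_i$ we use one of two flows.

- In the *hard-sphere* pseudo-trajectory $\Psi^{H}$, the spheres reflect on each other. If adding sphere $i$ creates an overlap, we set $u_l=0$ for all $l\ge i$.
- In the *Enskog* pseudo-trajectory $\Psi^{E}$, the spheres move freely and may overlap.

Then

$$
F_n(t,Z_n)=\sum_{m\ge0}\sum_{a}\int\prod_{i=1}^m u_i^H\;F_N^0\big(\Psi^H(0)\big)\prod_{i=1}^m dt_i\,d\omega_i\,dv_i, \tag{3.6}
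$$

$$
f(t)^{\otimes n}(Z_n)=\sum_{m\ge0}\sum_{a}\int\prod_{i=1}^m u_i^E\;(f^0)^{\otimes N}\big(\Psi^E(0)\big)\prod_{i=1}^m dt_i\,d\omega_i\,dv_i. \tag{3.7}
$$

Formula (3.7) with $n=1$ defines $f$. Once absolute convergence is known, splitting the trees at $t_1$ gives the mild form of (1.1). The factorization for general $n$ holds because the trees of different roots do not interact.

Fix $X_n$. Let $\nu_m$ be the product of counting measure on the parents $a$, Lebesgue measure on the ordered times, the measures $d\omega_i$, and $M(v_p)\,dv_p$ for all $N$ spheres, roots included. There are at most $N^m$ choices of parents, so the total mass of $\nu_m$ is at most

$$
N^mt^m/m!\le e^Nt^m .
$$

Both flows conserve energy. By (3.3), after integration in $V_n$, the $m$-th term of either series is at most $\lambda^N\int\prod|u_i|\,d\nu_m$.

### 3.5 A short time estimate

**Lemma 1.** *Let $A$ be an event depending only on the $\omega_i$ and the $v_p$. Let $P(A)$ be its probability when these variables are independent, uniform and Maxwellian respectively. For either flow,*

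$$
\int\mathbf 1_A\prod_{i=1}^m|u_i|\,d\nu_m\le 11^N\,t^m\,P(A)^{1/2}.
$$

*Proof.* Put $\mathcal E=\sum_p|v_p|^2$, and fix the velocities $v_p$ and the times. The velocities at time $t_i^+$ do not depend on $(a_l,\omega_l)$ for $l\ge i$. Their squares sum to at most $\mathcal E$. Hence

$$
\sum_{a_i}\int u_i^2\,d\omega_i\le\frac1d\sum_{a_i}\big|v_i-v_{a_i}(t_i^+)\big|^2\le2Ny_i,
\qquad y_i=\frac{|v_i|^2}{d}+\frac{\mathcal E}{Nd}.
$$

We have $y_i\le4e^{y_i/4}$ and $\sum_iy_i\le2\mathcal E/d$. Integrating successively for $i=m,\dots,1$ gives

$$
\sum_a\int\prod_iu_i^2\,d\omega_i\le(8N)^me^{\mathcal E/(2d)} .
$$

Now $\int e^{|v|^2/(2d)}M\,dv=(1-1/d)^{-d/2}\le2$. It follows that

$$
\int\prod_iu_i^2\,d\nu_m\le8^m2^Ne^Nt^m .
$$

Also $\nu_m(A)\le e^Nt^mP(A)$. The Cauchy–Schwarz inequality concludes the proof, since $4e<11$. ∎

For $t\le T^\star$ we have $11\lambda t\le0.11$. Both series therefore converge geometrically, uniformly in $d$.

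### 3.6 Locating recollisions

Let $L=8\sqrt{\log d}$ and $m\le10\log d$. For two distinct roots, let $y$ be a shortest representative in $\mathbb R^d$ of the difference of their positions, so that $|y|\ge2$.

We call the parameters *regular* if, for all $p\ne q$, all $i\neq l$ and all such $y$,

$$
|v_p|\le2\sqrt d,\qquad |v_p-v_q|\ge\sqrt d,\qquad |\omega_i\cdot v_p|\le L,
$$

$$
|\omega_i\cdot\omega_l|\le\frac L{\sqrt d},\qquad|\omega_i\cdot y|\le\frac{L|y|}{\sqrt d}.
$$

By (3.1) and the tail bounds for the $\chi^2$ law,

$$
P(\text{not regular})\le CN^3d^{-8}. \tag{3.8}
$$

Set

$$
\eta=\frac{24\,mL^2}{\sqrt d}.
$$

We call an index $i<m$ *critical* if $|u_i^E|\le\eta$ and $t_i-t_{i+1}\le\eta$.

**Lemma 2.** *Let the parameters be regular, $t\le1$ and $d\ge d_0(n)$. In $\Psi^E$ the following hold.*

*(i) We have $|v_p(s)-v_q(s)|\ge\sqrt d/2$ for all $p\neq q$ and all $s$.*

*(ii) Two spheres that are not a parent and its child stay at distance larger than $1$.*

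*(iii) If $i$ is not critical, the spheres $i$ and $a_i$ stay at distance larger than $1$ on $[0,t_i)$.*

*Proof.* The velocities have the form

$$
v_p(s)=v_p+\sum_l c_{p,l}(s)\,\omega_l,\qquad |c_{p,l}(s)|\le|u_l|,
$$

where only the indices $l$ with $t_l\ge s$ contribute. By induction on $l$,

$$
|u_l|\le2L+m\cdot3L\cdot\frac L{\sqrt d}\le3L .
$$

Hence $|v_p(s)-v_p|\le3mL\le\sqrt d/4$. This proves (i), and shows that all speeds are at most $3\sqrt d$.

*Proof of (ii).* Follow the line of ancestors of $p$ up to its root. The position $x_p(s)$ is the position of that root at time $t$, plus the sum of the $\omega_l$ along the line, plus a displacement of length at most $3/\sqrt d$.

Suppose that $p$ and $q$ are at distance $k\ge2$ in the same tree. Up to an error $6/\sqrt d$, their relative position is a signed sum $\Sigma$ of $k$ distinct vectors $\omega_l$, and

$$
|\Sigma|^2\ge k-\frac{m^2L}{\sqrt d}\ge\frac32 .
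$$

Suppose next that they belong to different trees. Up to the same error, their relative position is $y+\Sigma$, where $\Sigma$ is a signed sum of at most $m$ vectors $\omega_l$. Then

$$
|y+\Sigma|^2\ge|y|^2-\frac{2mL|y|}{\sqrt d}\ge3 .
$$

In both cases the other periodic images are at distance at least $\ell/2-m-1>1$.

*Proof of (iii).* Let $w(\sigma)$ be the velocity of $i$ relative to $a_i$ at time $t_i-\sigma$. Their relative position at that time is

$$
r(\sigma)=\omega_i-\frac1d\int_0^\sigma w .
$$

As long as $\sigma<t_i-t_{i+1}$, we have $\omega_i\cdot w=-|u_i|$. Afterwards this quantity changes by at most $3mL^2/\sqrt d=\eta/8$.

Moreover $w$ stays within $\sqrt d/2$ of the fixed vector $v_i-v_{a_i}$, whose length is at least $\sqrt d$. Thus $\big|\int_0^\sigma w\big|\ge\sigma\sqrt d/2$. Expanding the square gives

$$
|r(\sigma)|^2-1\ \ge\ \frac{2\sigma}d\Big(|u_i|+\frac\sigma8-\frac\eta8\,\mathbf 1_{\sigma>t_i-t_{i+1}}\Big).
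$$

If $|r(\sigma)|\le1$ for some $\sigma\in(0,t_i]$, then $|u_i|\le\eta/8$ and $t_i-t_{i+1}<\sigma\le\eta$. In particular $i<m$, and $i$ is critical. ∎

It remains to measure the critical parameters. For either flow and for $i<m$, let $K_i$ be the set on which all $|v_p|\le2\sqrt d$ and

$$
|u_i|\le\eta,\qquad t_i-t_{i+1}\le\eta,\qquad|v_i-v_{a_i}(t_i^+)|\ge\sqrt d/2 .
$$

**Lemma 3.** *For either flow,*

$$
\int\mathbf 1_{K_i}\prod_{l=1}^m|u_l|\,d\nu_m\le2N\eta^3\,(4t)^{m-1}e^N .
$$

*Proof.* We integrate in the same order as in Lemma 1. On $K_i$ we have $\mathcal E\le4Nd$. For $l\ne i$ it follows that

$$
\sum_{a_l}\int|u_l|\,d\omega_l\le\frac1{\sqrt d}\sum_{a_l}|v_l-v_{a_l}(t_l^+)|\le2N+\sqrt{N\mathcal E/d}\le4N .
$$

At step $i$, the lower bound on the relative speed shows that $u_i$ has density at most $2$ under $d\omega_i$. Hence

$$
\sum_{a_i}\int|u_i|\,\mathbf 1_{|u_i|\le\eta}\,d\omega_i\le2N\eta^2,
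$$

where the sum runs over the parents satisfying that lower bound.

The times with $t_i-t_{i+1}\le\eta$ have measure at most $\eta\,t^{m-1}/(m-1)!$. Multiplying these bounds and using $N^{m-1}/(m-1)!\le e^N$ proves the lemma. ∎

### 3.7 Proof of Theorem 1

Subtract (3.7) from (3.6) and integrate the absolute value in $V_n$. We divide the parameters into four classes.

*Large trees.* By Lemma 1, the terms with $m>10\log d$ contribute at most $Cd^{-10}$.

*Irregular parameters.* By Lemma 1 and (3.8), they contribute at most $Cd^{-4}$.

*Regular parameters without a critical index.* By Lemma 2, the spheres of $\Psi^E$ touch only when they are added. Therefore $\Psi^H=\Psi^E$, the factors $u_i$ coincide, and $\Psi^E(0)\in\mathcal D_N$. By (3.3) and Lemma 1, these parameters contribute at most

$$
\delta\sum_mN^2(11\lambda)^Nt^m\le C\delta .
$$

*Regular parameters with a critical index.* Let $i$ be the smallest critical index. By Lemma 2, the two flows coincide down to time $t_i$, the addition of sphere $i$ included. The parameters thus belong to $K_i$ for both flows. By Lemma 3, their contribution is at most

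$$
2\sum_{m\ge2}m\,\lambda^N\,2N\eta^3(4t)^{m-1}e^N
\le C\,\frac{\log^3d}{d^{3/2}}\sum_{m\ge2}m^4N\,(4e\lambda t)^{m-1}.
$$

The last series is bounded, because $4e\lambda t\le0.11$. This proves Theorem 1. ∎

## 4 Dynamical correlations

Theorem 1 concerns averages over the initial state. We now show that a single configuration behaves in the same way. Let $h$ be a real measurable function of the trajectory of one sphere on $[0,t]$, with $|h|\le1$, and put

$$
S=\sum_ih\big(z_i([0,t])\big).
$$

**Theorem 2 (Cumulants and concentration).** *Consider the state $\mathbb P_a$ with $\lambda\le10^{-2}$. Let $t\le10^{-3}$ and let $d$ be large enough. The cumulants of $S$ satisfy*

$$
|\kappa_k(S)|\le k!\,\mu\qquad(k\ge1),
$$

*and for $0<r\le2$,*

$$
\mathbb P_a\big(|S-\mathbb ES|\ge r\mu\big)\le2e^{-\mu r^2/8}.
$$

*In particular, for each measurable $\varphi$ with $|\varphi|\le1$, the inequality*

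$$
\Big|\frac1\mu\sum_i\varphi(z_i(t))-\frac1{\ell^d}\int\varphi\,f(t)\,dz\Big|\le C\,\frac{\log^3d}{d^{3/2}}
$$

*holds with probability at least $1-2\exp\big(-\mu/(8d^3)\big)$.*

We have made no attempt to optimize the numerical constants.

### 4.1 The volume of a cluster

A configuration in $\mathcal D_n$ is a *cluster on $[0,t]$* if its collision graph on that interval is connected when its spheres evolve alone. Put

$$
m_i=1+|v_i|^2/d,\qquad m(I)=\sum_{i\in I}m_i .
$$

The weight $m(I)$ is conserved when the group $I$ evolves alone. Moreover $|v_i-v_j|/\sqrt d\le m_im_j$. For two groups evolving separately we therefore have, at all times,

$$
\sum_{i\in I,\ j\in J}\frac{|v_i(s)-v_j(s)|}{\sqrt d}\le m(I)\,m(J). \tag{4.1}
$$

Fix the initial velocities. Let $\mathcal V_I(t)$ be the volume of the set of initial positions, modulo a common translation, for which $I$ is a cluster on $[0,t]$.

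**Lemma 4.** *If $|I|=n$, then $\mathcal V_I(t)\le(bt)^{n-1}W_I$, where*

$$
W_I=\sum_{\text{trees }\mathcal T\text{ on }I}\ \prod_{\{i,j\}\in\mathcal T}m_im_j=m(I)^{n-2}\prod_{i\in I}m_i .
$$

*Proof.* The second equality is the weighted Cayley formula. We prove the bound by induction on $n$, the case $n=1$ being trivial.

At the time $s$ when the collision graph becomes connected, a collision joins two groups $J$ and $J'$. Both are clusters on $[0,s]$, and both have evolved alone until then. Fix the positions inside each group. By (3.2) and (4.1), the relative translations that produce a first contact during $ds$ have volume at most $b\,m(J)m(J')\,ds$. Hence

$$
\mathcal V_I(t)\le b\sum_{\{J,J'\}}m(J)\,m(J')\int_0^t\mathcal V_J(s)\,\mathcal V_{J'}(s)\,ds,
$$

where the sum runs over the partitions of $I$ into two nonempty sets.

Counting trees with one marked edge gives

$$
\sum_{\{J,J'\}}m(J)\,m(J')\,W_JW_{J'}=(n-1)W_I .
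$$

Since $\int_0^ts^{n-2}\,ds=t^{n-1}/(n-1)$, the induction closes. ∎

### 4.2 Cumulant generating function

We use the following form of the Kotecký–Preiss theorem [17]. Let $w$ be a finite complex measure on a space equipped with a symmetric measurable incompatibility relation $\not\sim$. Suppose that a function $A\ge0$ satisfies

$$
\int\mathbf 1_{\gamma\not\sim\gamma'}\,e^{A(\gamma')}\,|w|(d\gamma')\le A(\gamma)\quad\text{for all }\gamma,
\qquad\int e^A\,d|w|<\infty . \tag{4.2}
$$

Then the partition function

$$
\Xi=\sum_{k\ge0}\frac1{k!}\int\prod_{i<j}\mathbf 1_{\gamma_i\sim\gamma_j}\prod_{i=1}^kw(d\gamma_i)
$$

is the exponential of its cluster series. That series converges absolutely, and its absolute sum is at most $\int e^A\,d|w|$.

*Proof of Theorem 2.* Following [4], we decompose a configuration into the connected components of its collision graph. Two clusters are declared incompatible if, when they evolve separately, two of their spheres come within distance $1$ during $[0,t]$. For $\zeta\in\mathbb C$, define a measure on the clusters of $n$ spheres by

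$$
w_\zeta(d\gamma)=\frac1{n!}\prod_{i=1}^n e^{\zeta h(z_i([0,t]))}\,a(z_i)\,\frac{dz_i}b .
$$

Up to null sets, a configuration without overlaps is the same as a family of compatible clusters. Therefore

$$
\mathbb E\,e^{\zeta S}=\Xi(\zeta)/\Xi(0).
$$

Let $|\zeta|\le1$ and take $A(\gamma)=m(\gamma)$. Let $\gamma$ and $\gamma'$ have $n$ and $n'$ spheres. By (3.2) and (4.1), the translations of $\gamma'$ that are incompatible with $\gamma$ have volume at most

$$
b\big(nn'+t\,m(\gamma)m(\gamma')\big)\le b\,m(\gamma)\big(n'+t\,m(\gamma')\big).
$$

We now use $a\le\lambda M$, the inequality $n'\le m(\gamma')$, and Lemma 4. The first integral in (4.2) is then at most $m(\gamma)\sum_{n\ge1}J_n$, where

$$
J_n=\frac{\lambda^nt^{n-1}}{n!}\,\Big\langle e^{2m}\,(n+tm)\,m^{n-2}\prod_{i=1}^nm_i\Big\rangle,
\qquad m=\sum_{i=1}^nm_i .
$$

The brackets denote the average over independent Maxwellian velocities.

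As $d\to\infty$, the weight $m_1$ tends to $2$, and its exponential moments converge. For large $d$ this gives

$$
J_1=\lambda\big\langle e^{2m_1}(1+tm_1)\big\rangle\le0.6,
\qquad\lambda\big\langle m_1e^{3m_1}\big\rangle\le9 .
$$

For $n\ge2$ we use $n+tm\le2m$ and $m^{n-1}/n!\le e^m$ to obtain

$$
J_n\le2\cdot9^n\,t^{n-1}.
$$

Hence $\sum_nJ_n<1$ for $t\le10^{-3}$. The same computation, with a free translation over $\mathbb T$, gives $\int e^A\,d|w_\zeta|\le\mu$.

These bounds are uniform in $|\zeta|\le1$. So $\log\Xi(\zeta)$ is analytic in the unit disc and bounded there by $\mu$. Cauchy's estimates give $|\kappa_k(S)|\le k!\,\mu$.

For real $|\zeta|\le1/2$ it follows that

$$
\log\mathbb E\,e^{\zeta(S-\mathbb ES)}\le2\mu\zeta^2 .
$$

Markov's inequality with $\zeta=\pm r/4$ gives the deviation bound. The last assertion follows by taking $r=d^{-3/2}$ and applying Proposition 1 and Theorem 1. ∎

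## 5 Repeated collisions

We finally show that the recollisions isolated in Lemma 2 do occur, with the frequency suggested by Lemma 3. Take $a=\lambda M$ with $\lambda<1$ fixed. The state $\mathbb P_a$ is then stationary and translation invariant. Its reduced density $\rho=\rho_d$ lies in $[\lambda e^{-\lambda},\lambda]$.

Call a collision of a sphere *enclosed* if the previous and the next collisions of that sphere are both with the same third sphere. Let $R_d$ be the mean number of enclosed collisions per sphere and per unit time.

**Theorem 3 (Repeated collisions).**

$$
\liminf_{d\to\infty}\ \frac{d^{3/2}R_d}{\rho_d^2}\ \ge\ \frac{\sqrt2}{16\pi}.
$$

*Proof.* Consider a collision at time $0$ between spheres $1$ and $3$, with

$$
x_3=x_1+\omega',\qquad u=(v_1-v_3)\cdot\omega'>0 .
$$

All velocities are taken just before this collision. Let sphere $2$ be at $x_1+y$. By stationarity and the flux formula,

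$$
R_d=\frac1\rho\int F_3\;u_+\;\pi\;d\omega'\,\frac{dy}b\,dv_1\,dv_2\,dv_3 . \tag{5.1}
$$

Here $\pi$ is the conditional probability, given these three spheres, that the previous and next collisions of sphere $1$ are with sphere $2$. By Proposition 1,

$$
F_3=(1+o(1))\,\rho^3M^{\otimes3}
$$

on the configurations without overlap.

*Step 1: scaling.* Write $y=|y|\,\omega$ and $w=v_2-v_1$. Define $H$, $P$ and $g$ by

$$
|y|^2=1+\frac{2H}{d^2},\qquad y\cdot w=\frac P{\sqrt d},\qquad y\cdot\omega'=\frac g{\sqrt d}.
$$

For bounded $H$ we have

$$
\frac{dy}{b}=\frac{|y|^{d-2}}{d}\,dH\,d\omega=\frac{1+o(1)}{d}\,dH\,d\omega,
$$

and $g$ is asymptotically standard normal.

Given $y$ and $\omega'$, the pair $(y\cdot w,u)$ is centred Gaussian. Its variances are $2|y|^2$ and $2$, and its covariance is $-g/\sqrt d$. Let $\phi(u)=(4\pi)^{-1/2}e^{-u^2/4}$, where $\pi$ now has its usual meaning. On compact sets of $(H,P,u,g)$, the measure $M^{\otimes3}\,d\omega'\,(dy/b)\,dV_3$ therefore has an image equal to

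$$
(1+o(1))\;d^{-3/2}\,\phi(0)\,\phi(u)\;dH\,dP\,du\;\mathcal N(dg),
$$

where $\mathcal N$ is the standard normal law. Conditionally on these four variables, $|v_j|^2/d\to1$ and $|w|^2/d\to2$ in probability.

*Step 2: three spheres.* The collision at time $0$ changes $w$ into $w+u\omega'$, and hence $P$ into $P+ug$. Consider the free motion on either side of that collision. At time $\sigma/\sqrt d$, with $\sigma$ bounded,

$$
\frac{d^2}2\big(|x_2-x_1|^2-1\big)=
\begin{cases}
H+P\sigma+(1+o(1))\,\sigma^2,&\sigma<0,\\[2pt]
H+(P+ug)\,\sigma+(1+o(1))\,\sigma^2,&\sigma>0.
\end{cases}
$$

Let $\mathcal O$ be the open set defined by

$$
H>0,\qquad u>0,\qquad 2\sqrt H<P<-ug-2\sqrt H .
$$

On a compact subset of $\mathcal O$, with conditional probability tending to $1$, spheres $1$ and $2$ reach contact at two times $s_-<0<s_+$, both of order $d^{-1/2}$.

During $[s_-,s_+]$, spheres $2$ and $3$ stay at distance $\sqrt2+o(1)$. Spheres $1$ and $3$ touch only at time $0$, since they move freely on each side of it. In the three-sphere dynamics, the collision at time $0$ is thus enclosed.

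*Step 3: the other spheres.* Given the three spheres, the others have the law $\mathbb P_a$ conditioned on the absence of centres in three unit balls. By Proposition 1 this event has probability at least $e^{-3\lambda}$.

Let the other spheres evolve alone. They leave the sequence of Step 2 unchanged unless one of them enters one of the three moving unit balls, forwards or backwards from time $0$, during $[s_-,s_+]$.

We may assume that the three speeds are at most $2\sqrt d$. Under the unconditioned law, translation invariance, stationarity and (3.2) bound the mean number of entering spheres by $C\rho\,(s_+-s_-)$. Conditioning multiplies the corresponding probability by at most $e^{3\lambda}$. So the conditional probability in (5.1) is $1-O(d^{-1/2})$ on the configurations retained in Step 2.

*Step 4: the constant.* For $K>0$, the set $\{H>0,\ 2\sqrt H<P<K-2\sqrt H\}$ has area

$$
\int_0^{K^2/16}\big(K-4\sqrt H\big)\,dH=\frac{K^3}{48}.
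$$

We apply this with $K=-ug$ and exhaust $\mathcal O$ by compact sets in (5.1). This gives

$$
\liminf_{d\to\infty}\frac{d^{3/2}R_d}{\rho_d^2}\ \ge\ \frac{\phi(0)}{48}\int_0^\infty u^4\phi(u)\,du\int_0^\infty g^3\,\mathcal N(dg)
=\frac1{48}\cdot\frac1{2\sqrt\pi}\cdot6\cdot\sqrt{\frac2\pi}=\frac{\sqrt2}{16\pi}.
$$

This proves Theorem 3. ∎

Theorems 1 and 3 confirm the kinetic equation predicted in [6] on the scale of the mean free time, and they qualify the mechanism proposed there. Almost orthogonality rules out contacts between spheres that are not neighbours in a collision tree. It does not rule out a second collision of the same pair, whose frequency decays only as a power of the dimension.
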